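\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{On the number of positive solutions of two sparse equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the number of non-degenerate positive solutions of two real polynomial equations in two unknowns is not bounded by any polynomial in the number of monomials. This gives a negative answer to the polynomial form of Kushnirenko's problem. We also show that $fg+1$ can have $t^{2-o(1)}$ real roots when $f$ and $g$ have $t$ monomials, and that for every $m$, a sum of a constant number of products of $m$ such polynomials can have $t^{m-o(1)}$ real roots. In both cases, the exponent given by Descartes' rule of signs is therefore the true one.
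\end{abstract}

\section{Introduction}

Take two real equations $F(x,y)=G(x,y)=0$ with at most $t$ monomials each. How many non-degenerate solutions can they have in the positive quadrant? For one equation in one unknown, Descartes' rule of signs gives the answer $t-1$. Kushnirenko conjectured the bound $(t-1)^2$ for two equations, but Haas \cite{Haas} found two trinomials with five solutions. Khovanskii \cite{Kho} proved a bound of the form $2^{O(t^2)}$, which was sharpened by Bihan and Sottile \cite{BS}. The constructions we know of have $O(t^2)$ solutions (see, e.g., \cite{Bihan}). A polynomial bound holds on average \cite{BET}, and also when one of the equations has low degree \cite{KPT}. Whether it holds in general is a central question about fewnomials, raised in both of these papers. We will show that it does not:

\begin{theorem*}
For every $C$ and every sufficiently large $t$, there are two real bivariate polynomials with at most $t$ monomials which have at least $t^C$ non-degenerate common zeros in the positive quadrant.
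\end{theorem*}

The proof comes from algebraic complexity. The Real $\tau$-Conjecture of Koiran \cite{Koiran} asserted that a sum of $k$ products of $m$ polynomials with $t$ monomials has at most $(kmt)^{O(1)}$ real roots. Koiran et al.\ \cite{KPTT} made the same conjecture about vertices of Newton polygons, and Hrube\v{s} \cite{Hrubes} proved that the first conjecture implies the second. Both were recently refuted, see Frijio \cite{Frijio}. That counterexample depends on cancellations among an unbounded number of products. It leaves open what happens for bounded $k$ and $m$, and in particular the best known special case, the polynomial $fg+1$. We will determine the exponent in this case: the trivial quadratic bound on the number of real roots is essentially tight.

\section{Statement and discussion of main results}

All polynomials have real coefficients. A polynomial is \emph{$t$-sparse} if it has at most $t$ monomials. A solution of a system is \emph{non-degenerate} if the Jacobian determinant does not vanish at it. Our main theorem holds for systems of a rather special form.

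\begin{theorem}\label{thm:plane}
For every $C$ there is a $D$ such that the following holds for all sufficiently large $t$. There exist $t$-sparse polynomials $y-a(x)$ and $G(x,y)$, with $\deg_yG\le D$, such that the system
\[ y=a(x)\,,\qquad G(x,y)=0 \]
has at least $t^C$ non-degenerate solutions with $x,y>0$.
\end{theorem}

Adding equations $x_i=1$, we see that there is no polynomial fewnomial bound in any fixed dimension greater than one. The theorem is proved in Section \ref{sec:plane}.

If $f,g$ are $t$-sparse and univariate, then $fg+1$ has at most $t^2$ positive roots, unless it is zero. The question whether the truth is linear appears in \cite{Koiran}. Neither a subquadratic bound nor a superlinear example has been known, see \cite{JPSZ}. In Section \ref{sec:fg}, we prove:

\begin{theorem}\label{thm:fg}
For every $\epsilon>0$ and all sufficiently large $t$, there exist $t$-sparse $f(x),g(x)$ such that $fg+1$ is non-zero and has at least $t^{2-\epsilon}$ distinct positive roots.
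\end{theorem}

In contrast, the Newton polygon of a bivariate $fg+1$ has only $O(t^{4/3})$ vertices \cite{KPTT}. Many vertices give rise to many real roots by \cite{Hrubes}, but the two extremal problems thus have different exponents.

For a sum of $k$ products of $m$ polynomials, Descartes' rule gives fewer than $kt^m$ positive roots. This exponent is also correct, already for constant $k$.

\begin{theorem}\label{thm:sum}
For every $m\ge2$ there is a $k$ such that the following holds for every $\epsilon>0$ and all sufficiently large $t$. There exist $t$-sparse $f_{i,j}(x)$ such that $\sum_{i=1}^k\prod_{j=1}^mf_{i,j}$ is non-zero and has at least $t^{m-\epsilon}$ distinct positive roots.
\end{theorem}

\paragraph{An application to a product plus one}
The second open problem in \cite{KPTT} concerns the Newton polygon of $f_1\cdots f_m+1$, for which a bound $2^{O(m)}t^{O(1)}$ is suggested as a possibility. No function of $m$ can play the role of $2^{O(m)}$ here.

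\begin{cor}\label{cor:product}
For every $C$ there is an $m$ such that, for all sufficiently large $t$, a non-zero polynomial $f_1\cdots f_m+1$ with $t$-sparse $f_i$ can have $t^C$ distinct positive roots if it is univariate, and a Newton polygon with $t^C$ vertices if it is bivariate.
\end{cor}

Our results do not refute the weak bound $2^{(m+\log kt)^c}$, $1<c<2$, which by \cite{KPTT} would still imply that the permanent is hard. They also leave open the number of vertices of the Newton polygon of $fg+1$.

\paragraph{The method}
We start from the construction in \cite{Frijio}. That paper points to related constructions in \cite{SAT,Gerko} and credits \cite{SAT,OpenAI} as an inspiration. A polynomial with many real roots is viewed as a polynomial in many variables, one for each digit of the exponent. It is then written as a relatively short sum of products whose factors involve disjoint sets of variables. This is recalled in Section \ref{sec:networks}, where we claim no novelty.

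The new step, Lemma \ref{lem:split}, is that every product can be made to use its own pseudo-random partition of the variables. Suppose that $P=\sum_\tau f_\tau g_\tau$ is such a decomposition. Then
\[ P=\Big(\sum_\tau f_\tau\Big)\Big(\sum_\tau g_\tau\Big)-\sum_{\tau\ne\tau'}f_\tau g_{\tau'}\,. \]
Every term $f_\tau g_{\tau'}$ with $\tau\neq\tau'$ misses about a quarter of the variables. Hence the last sum is much sparser than $P$, and we have replaced a long sum of products by a single product and a sparse correction. The three theorems are obtained by iterating this in three different ways.

\paragraph{Some notation}
We write $[n]:=\{1,\dots,n\}$, and $\one[\cdot]$ is the indicator of a condition. Logarithms of numbers are in base two. By the \emph{degrees} of a multivariate polynomial we mean its degrees in the individual variables.

\section{Networks}\label{sec:networks}

Throughout, $q$ is a large integer and $d:=q^4$. A \emph{constant} is a quantity independent of $q$. The variables $z_1,\dots,z_d$, which we identify with their indices, are divided into $q$ \emph{cells} of $q^3$ consecutive variables.

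A \emph{network} consists of finitely many bits and finitely many \emph{tables}. A table reads some of the bits, whose number is its \emph{arity}, and returns a polynomial in $z_1,\dots,z_d$. It is \emph{scalar} if it always returns a real number. The \emph{value} of the network is the sum, over all settings of the bits, of the product of the tables.

A polynomial is \emph{$C$-tame} if it is the value of a network such that
\begin{itemize}
\item every arity is at most $Cq^3$, and the arities add up to at most $Cd$;
\item all tables are scalar except for one table per cell, whose entries involve only the variables of that cell.
\end{itemize}
\emph{Tame} means $C$-tame for a constant $C$. A scalar multiple of a $C$-tame polynomial is $C$-tame, and a product of two of them is $2C$-tame.

\subsection{A tame polynomial with many roots}\label{sec:theta}

Let $B\ge2$ be a constant power of two and $N:=B^d$. For $0\le n<N$, let $n_1,\dots,n_d$ be the digits of $n$ in base $B$, starting from the lowest. Set
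\[ \Theta:=\sum_{n=0}^{N-1}(-1)^n4^{-n^2}z_1^{n_1}\cdots z_d^{n_d}\,. \]
We say that a polynomial in $z_1,\dots,z_d$ \emph{oscillates} if, after the substitution
\begin{equation}\label{eq:subst} z_v:=x^{B^{v-1}}\,, \end{equation}
its sign at $x=16^j$ is $(-1)^j$ for every $0\le j<N$. It then has at least $N-1$ distinct positive roots. Oscillation is preserved by small perturbations, and (\ref{eq:subst}) does not increase the number of monomials.

\begin{lemma}\label{lem:theta}
$\Theta$ is tame and oscillates.
\end{lemma}

\begin{proof}
The value at $x=16^j$ is $4^{j^2}\sum_n(-1)^n4^{-(n-j)^2}$. The term $n=j$ determines the sign, since $2\sum_{i\ge1}4^{-i^2}<1$.

For tameness, we use the interpolation from \cite{Frijio}. Let $R:=B^{q^2}$ and write $n=\sum_{0\le i,j<q}n_{i,j}R^{i+qj}$ with $0\le n_{i,j}<R$. Put $\omega_i(X):=\sum_jn_{i,j}X^j$ and $\omega:=\sum_iR^i\omega_i$. Then $n=\omega(R^q)$, and Lagrange interpolation gives
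\begin{equation}\label{eq:square} n^2=\sum_{s=0}^{2q-1}\lambda_s\,\omega(s)^2 \end{equation}
with integers $\lambda_s$ independent of $n$. The bits of the network encode $n$ and the $2q^2$ numbers $\omega_i(s)$, each of which takes $O(q^2)$ bits. For every $i$, a table checks that the numbers $\omega_i(s)$ agree with $n_{i,0},\dots,n_{i,q-1}$. For every $s$, a table reads $\omega_0(s),\dots,\omega_{q-1}(s)$ and returns $4^{-\lambda_s\omega(s)^2}$. One table per cell returns the corresponding part of the monomial, and one table returns $(-1)^{n_1}$. These are $O(q)$ tables of arity $O(q^3)$.
\end{proof}

\subsection{Cutting a network}

Let $\PP(e)$ be the set of partitions of the integer $e\ge0$. It is classical that $|\PP(e)|\le\exp(3\sqrt e)$. The following identity is Lemma 3.1 of \cite{Frijio}. Since everything else rests on it, we recall its proof.

\begin{lemma}\label{lem:identity}
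Let $a,a'$ range over $\PP(e_0)$ and $b,b'$ over $\PP(e_1)$, and let $E:=2(e_0+e_1)$. Then
\[ \one[a=a']\,\one[b=b']=\sum_{s=0}^{E}K_s(a,b,a',b')\,, \]
where the real functions $K_s$ have the following property. As a matrix with rows $(a,b)$ and columns $(a',b')$, $K_s$ has rank at most $(s+1)^2|\PP(s)|$. As a matrix with rows $(a,b')$ and columns $(a',b)$, it has rank at most $(E-s+1)^2|\PP(E-s)|$.
\end{lemma}

\begin{proof}
Let $\phi(x):=(1-x)/(1-\zeta x)$. For $k,j\ge1$, let $\beta_{k,j}(\zeta)$ be $-j$ times the coefficient of $x^j$ in $\phi(x)^k$. It is a polynomial of degree at most $j$ which vanishes at $\zeta=1$. Taking formal logarithms in
$1-\zeta\phi(x)\phi(y)=\frac{(1-\zeta)(1-\zeta xy)}{(1-\zeta x)(1-\zeta y)}$, we obtain
\begin{equation}\label{eq:orth} \sum_{k\ge1}\frac{\zeta^k}{k}\beta_{k,i}\beta_{k,j}=i\zeta^i\,\one[i=j]\,. \end{equation}
Consider all the parts of the four partitions. Give a pair of parts of sizes $i,j$ the weight
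\[
\begin{array}{ll}
0 & \hbox{if they come from the same partition,}\\
i\zeta^i\,\one[i=j] & \hbox{if they come from $a,a'$ or from $b,b'$,}\\
\zeta^i\beta_{i,j}(\zeta) & \hbox{if they come, in this order, from $a,b'$ or from $a',b$,}\\
\zeta^j\beta_{i,j}(1/\zeta) & \hbox{if they come, in this order, from $a,b$ or from $a',b'$.}
\end{array}
\]
Let $H(\zeta)$ be the sum, over perfect matchings of the parts, of the product of the weights. It is a polynomial of degree at most $E$. We have $H(1)=u(a)u(b)\one[a=a']\one[b=b']$, where $u(a):=\prod_kk^{m_k}m_k!$ if $a$ has $m_k$ parts of size $k$. Let $K_s$ be the coefficient of $\zeta^s$ in $H/(u(a)u(b))$.

Put $\xi_k:=k\one[k=i]$ for a part $i$ of $a$ or $a'$, and $\xi_k:=\beta_{k,j}(\zeta)$ for a part $j$ of $b$ or $b'$. By (\ref{eq:orth}), the weight between a part of $a$ or $b$ and a part of $a'$ or $b'$ equals $\sum_k\zeta^k\xi_k\xi'_k/k$, where $\xi,\xi'$ belong to the two parts. Expand these sums, and regard the multiset of the chosen indices $k$ as a partition $\pi$. Once we fix the inner pairs on each side and the indices of the remaining parts, the number of ways of joining the two sides depends only on $\pi$. Hence
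\[ H=\sum_{e\ge0}\zeta^e\sum_{\pi\in\PP(e)}U_\pi(a,b)V_\pi(a',b')\,, \]
where $U_\pi,V_\pi$ are polynomials in $\zeta$. Extracting the coefficient of $\zeta^s$ gives the first rank bound. Exchanging $b$ and $b'$ turns every weight $W(\zeta)$ into $\zeta^{i+j}W(1/\zeta)$, and so it turns $H(\zeta)$ into $\zeta^EH(1/\zeta)$. This gives the second bound.
\end{proof}

The next lemma is the graph reduction of \cite{Frijio}, arranged so that the factors are again networks of linear size.

\begin{lemma}\label{lem:cut}
For all $p\ge2$ and $C,\gamma>0$ there exist $\ell$ and $C'$ such that the following holds for large $d$, with $k:=\lfloor2^{\gamma d}\rfloor$. Suppose that every table of a network is placed at a point of $[p]^\ell$, and that the arities at each point add up to at most $Cd/p^\ell$. Then the value of the network equals
\[ \sum_{\chi\in[\ell]}\sum_{\kappa\in[k]}\prod_{j\in[p]}f_{\chi,\kappa,j}\,. \]
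Here $f_{\chi,\kappa,j}$ is the value of a network which consists of the original tables placed at points with $\chi$-th coordinate $j$, and of auxiliary scalar tables of arity at most $C'$ and total arity at most $C'd$. Neither the auxiliary tables nor the sets of bits read by the tables depend on the entries of the original tables.
\end{lemma}

\begin{proof}
Let $L,\lambda$ be constants to be chosen, $\ell:=2^L$ and $K:=p^\ell$. Give every table private copies of its bits. Join consecutive copies of a bit by a \emph{wire}, that is, an equality test, oriented arbitrarily. At most $2Cd/K$ wire ends lie at any point. Subdivide every wire by a new bit placed at an independent, uniformly random point. The expected number of wires from one given point to another (or to itself) is now at most $4Cd/K^2$. By Chebyshev's inequality, we can assume that all these numbers are at most $5Cd/K^2$. Adding wires between new bits forced to be zero, we make all of them equal to $\lambda\nu\le6Cd/K^2$, where $2^L$ divides $\nu$.

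Let $e:=(\lambda+1)^2$. A string of $\lambda$ bits can be encoded in $\PP(e)$: take the corresponding subset of $\{2,\dots,\lambda+1\}$ and add ones. Using auxiliary tables, we can thus replace $\lambda$ parallel wires by an \emph{edge of weight $e$}, by which we mean an equality test between two elements of $\PP(e)$. There are $\nu$ edges for every ordered pair of points, and $M\le6Cd/\lambda$ edges in total.

We now perform $L$ rounds. In a round, divide the remaining coordinates into two halves, so that a point is a pair $(i,j)$ of a row and a column. Match half of the edges $(i,j)\to(i',j')$ with half of the edges $(i,j')\to(i',j)$, so that every edge is used once. If the ends of the first edge are $a,a'$ and those of the second are $b,b'$, then $a,b$ lie in row $i$ and $a',b'$ in row $i'$, whereas $a,b'$ lie in column $j$ and $a',b$ in column $j'$. Expand every matched pair by Lemma \ref{lem:identity}, and fix its index $s$. The sum of the numbers $s$ and the sum of the numbers $E-s$ add up to twice the total weight of the edges. Hence one of them is at most the total weight. Suppose it is the first. Write each $K_s$ as a sum of $(s+1)^2$ expressions
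\[ \sum_{\pi,\pi'\in\PP(s)}U(a,b,\pi)\,\one[\pi=\pi']\,V(a',b',\pi')\,, \]
and fix one of them. Merge every row into a single point. The pair has become two auxiliary tables and one edge $i\to i'$ of weight $s$. In the other case, we do the same with columns.

A round halves the number of coordinates and the number of edges. It keeps the edges evenly distributed among ordered pairs of points, and does not increase the total weight. All weights stay at most $4^Le$, and so the auxiliary tables have constant arity and there are $O(d)$ of them. Altogether we have made at most $(4^Le+1)^{3M}$ different sequences of choices.

At the end, one coordinate $\chi$ remains, and we have $p$ points joined by $M/2^L$ edges of total weight at most $Me$. Fixing the partition on every edge turns the value into a product over the $p$ points. By the Cauchy--Schwarz inequality, this can be done in at most
\[ \exp\Big(3\sqrt{2^{-L}M\cdot Me}\Big)\le\exp\big(36\,C\,2^{-L/2}d\big) \]
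ways. Choose $L$ so that this is at most $2^{\gamma d/2}$, and then $\lambda$ so that $(4^Le+1)^{3M}\le2^{\gamma d/2}$. Finally, add zero terms to obtain exactly $k$ terms for every $\chi$.
\end{proof}

\section{Splitting along random colourings}

In Lemma \ref{lem:cut}, exponentially many products share the same partition. We now give every product a partition of its own. It will be essential that $\delta_0$ and $\Lambda$ below do not depend on $C$ and $D$.

\begin{lemma}\label{lem:split}
For all integers $p\ge2$, $r\ge1$ and every $\eta\in(0,1)$ there exist $\delta_0>0$ and $\Lambda$ such that the following holds for all constants $\delta\in(0,\delta_0]$, $C$, $D$ and all large $q$. Let $P_\alpha$ be at most $2^{\delta d}$ polynomials which are $C$-tame and have degrees less than $D$. Let $\WW$ be a collection of at most $2^{\delta d}$ subsets of $[d]$. Then there are disjoint sets of \emph{labels} $T_\alpha$ with $|T_\alpha|\le2^{\delta d}$, a colouring $R_\tau:[d]\to[p]$ for every label $\tau$, and decompositions
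\[ P_\alpha=\sum_{\tau\in T_\alpha}F_{\tau,1}\cdots F_{\tau,p} \]
with the following properties.
\begin{enumerate}
\item[(a)] For $\tau\in T_\alpha$, $F_{\tau,j}$ is a sum of at most $2^{\delta d}$ polynomials which are tame, with a common constant, and have degrees less than $\Lambda D$. Each of them involves only variables of $P_\alpha$, and at most $\eta d$ variables outside $R_\tau^{-1}(j)$.
\item[(b)] For every $W\in\WW$, all distinct labels $\tau_1,\dots,\tau_i\in\bigcup_\alpha T_\alpha$ with $i\le r$, and all colours $j_1,\dots,j_i$, the size of $W\cap R_{\tau_1}^{-1}(j_1)\cap\dots\cap R_{\tau_i}^{-1}(j_i)$ differs from $|W|/p^i$ by at most $\eta d$.
\end{enumerate}
\end{lemma}

The idea is to set aside a few variables as \emph{tags}. The exponents of the tags select the colouring of the other variables. The distribution of the tags among the factors records the index $\kappa$ of Lemma \ref{lem:cut}. We can then sum over $\kappa$ inside each factor, because the unwanted terms miss some of the tags and can be treated recursively.

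\begin{proof}
Set
\[ \beta:=\frac{1}{2p^p}\,,\quad \Lambda:=p^{1+2/(\beta\eta)}\,,\quad \delta_0:=\frac{\eta^2}{8r}\,,\quad b:=\lceil\log\Lambda D\rceil\,,\quad \mu:=\Big\lfloor\frac{\delta d}{3b}\Big\rfloor\,. \]
Let $k:=\lfloor2^{\gamma d}\rfloor$, where $0<\gamma\le\delta$ is sufficiently small in terms of $p,\delta,b$.

\medskip\noindent\emph{The recursion.}
A \emph{task} consists of a tame polynomial $Q$, a set $V$ containing its variables, and numbers $D_v$, $v\in V$, such that $Q$ has degree less than $D_v$ in $z_v$. We start from $Q=P_\alpha$, with $V$ the set of its variables and $D_v=D$. If $|V|\le\eta d$, the task produces one label, with factors $Q,1,\dots,1$ and an independent uniformly random colouring.

Otherwise, let $Z\subseteq V$ consist of $\mu$ variables with the smallest $D_v$; these are the tags. We will produce some labels and some new tasks. In each new task, at least $\beta\mu$ tags are removed from $V$, the numbers $D_v$ of the other tags are multiplied by $p$, and the remaining $D_v$ are unchanged.

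It follows that the depth of the recursion is at most $d/(\beta\mu)$, which is bounded by a constant. Along a branch, there are at most $d/\beta$ uses of variables as tags. Since $|V\setminus Z|\ge\eta d/2$, a variable chosen for $Z$ has previously been used at most $2/(\beta\eta)$ times. Hence we always have $D_v\le\Lambda D\le2^b$.

\medskip\noindent\emph{The colourings.}
Write $Q=\sum_wz^wQ_w$, where $w=(w_v)_{v\in Z}$ with $0\le w_v<D_v$, $z^w:=\prod_{v\in Z}z_v^{w_v}$, and $Q_w$ involves only variables of $V\setminus Z$. There are at most $2^{\delta d/3}$ vectors $w$.

Pad the binary description of $w$ to $d$ bits and cut it into $q^3$ blocks of $q$ bits. Encode each block by a word of length $q$ over an alphabet of constant size, so that different codewords agree in at most $\eta q/r^2$ places. (A random code over a large enough alphabet has this property.) For a cell $c\in[q]$, let $y_c(w)$ be the list of the $c$-th symbols of these $q^3$ words. It takes $O(q^3)$ bits. If $w\ne w'$, then $y_c(w)=y_c(w')$ for at most $\eta q/r^2$ cells.

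Let $\ell$ be a constant, specified in the next step. For every cell $c$ and every possible value of $y_c$, choose a uniformly random map from the cell to $[p]^\ell$, conditioned on taking no value more than $2q^3/p^\ell$ times. All these choices, in all tasks, are independent. Let $\sigma_w:[d]\to[p]^\ell$ agree on each cell $c$ with the map chosen for $y_c(w)$. The labels of our task are the pairs $(w,\chi)$ with $\chi\in[\ell]$, and $R_{w,\chi}$ is the $\chi$-th coordinate of $\sigma_w$.

\medskip\noindent\emph{A network for $Q_w$.}
Take a network showing that $Q$ is $C_1$-tame. For every cell $c$ and point $\xi\in[p]^\ell$, add a string of $b\lceil2q^3/p^\ell\rceil$ new bits. It is \emph{valid} if it lists an exponent less than $D_v$ for every $v\in V\setminus Z$ in the cell with $\sigma_w(v)=\xi$, followed by zeros. Add a table, placed at $\xi$, which returns the monomial with these exponents, or zero if the string is not valid. Replace the old table of the cell $c$ by a scalar table which also reads the new strings of $c$. It returns the coefficient, in the old entry, of the monomial whose exponents are given by $w$ on $Z$, by the new strings on $V\setminus Z$, and are zero outside $V$. The value of the new network is $Q_w$. Only the entries of its tables depend on $w$.

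The scalar tables have arity $o(d)$. Distribute them greedily among the points, in the same way for all $w$. For large $q$, the arities at each point then add up to at most $(C_1+5b)d/p^\ell$. The constant $C_1+5b$ does not depend on $\ell$, and so we can take $\ell$ from Lemma \ref{lem:cut}. We obtain
\[ Q_w=\sum_{\chi\in[\ell]}\sum_{\kappa\in[k]}\prod_{j\in[p]}f_{w,\chi,\kappa,j}\,. \]
The polynomial $f_{w,\chi,\kappa,j}$ involves only variables $v\in V\setminus Z$ with $R_{w,\chi}(v)=j$, in degrees less than $D_v$. It is tame, as we can merge the monomial tables of each cell.

\medskip\noindent\emph{Placing the tags.}
There exist maps $\pi_1,\dots,\pi_k:Z\to[p]$ such that for every non-constant $\bar\kappa=(\kappa_1,\dots,\kappa_p)\in[k]^p$, at least $\beta\mu$ tags $v$ satisfy
\begin{equation}\label{eq:miss} \pi_{\kappa_j}(v)\ne j\quad\hbox{for all } j\in[p]\,. \end{equation}
Indeed, choose the maps at random. For every $\kappa$, the set $\{j:\kappa_j=\kappa\}$ is a proper subset of $[p]$. Hence (\ref{eq:miss}) has probability at least $p^{-p}=2\beta$, independently for different $v$. By Hoeffding's inequality, the choice fails with probability at most $k^p\exp(-2\beta^2\mu)$, which is less than one if $\gamma$ is small.

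Define
\[ g_{w,\chi,\kappa,j}:=f_{w,\chi,\kappa,j}\prod_{v\in Z:\ \pi_\kappa(v)=j}z_v^{w_v}\,,\qquad F_{(w,\chi),j}:=\sum_{\kappa\in[k]}g_{w,\chi,\kappa,j}\,. \]
These factors satisfy (a). When we expand $\prod_jF_{(w,\chi),j}$ and sum over $w$ and $\chi$, the constant tuples $\bar\kappa$ contribute exactly $Q$. Therefore
\[ Q=\sum_{w,\chi}\prod_{j}F_{(w,\chi),j}+\sum_\chi\sum_{\bar\kappa\hbox{\scriptsize\ non-constant}}H_{\chi,\bar\kappa}\,,\qquad H_{\chi,\bar\kappa}:=-\sum_w\prod_jg_{w,\chi,\kappa_j,j}\,. \]
The polynomials $H_{\chi,\bar\kappa}$ are the new tasks. A tag satisfying (\ref{eq:miss}) does not occur in $H_{\chi,\bar\kappa}$, and any other tag has degree less than $pD_v$. A variable of $V\setminus Z$ occurs in only one factor of each product, and so it has degree less than $D_v$.

We must check that $H_{\chi,\bar\kappa}$ is tame in spite of the sum over $w$. By the last sentence of Lemma \ref{lem:cut}, the networks for $\prod_jg_{w,\chi,\kappa_j,j}$ are the same for all $w$, except for the entries of a constant number of tables per cell. The entries belonging to a cell $c$ depend only on $y_c(w)$ and on the coordinates of $w$ in $c$, that is, on $O(q^3)$ bits. Include $w$ and all $y_c(w)$ among the bits of the network, and let these tables read the bits they depend on. Add $q$ tables of arity $O(q^3)$ which check that $w_v<D_v$, and $q^3$ tables of arity $O(q)$ which check the encoding. After merging the non-scalar tables of each cell, this shows that $H_{\chi,\bar\kappa}$ is tame. We can let the tameness constant and $\ell$ depend only on the depth of the task, which is bounded.

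\medskip\noindent\emph{Counting.}
A task has at most $\ell k^p$ children, and our bound on the depth does not depend on $\gamma$. For small $\gamma$, each $P_\alpha$ thus gives rise to at most $2^{\delta d/2}$ tasks. A task has at most $\ell2^{\delta d/3}$ labels, and so $|T_\alpha|\le2^{\delta d}$. Note that the set of labels does not depend on the random maps defining the colourings.

To prove (b), fix $W$, the labels and the colours. Call a cell \emph{bad} if two of the labels come from the same task and have $w\ne w'$ but $y_c(w)=y_c(w')$. The bad cells contain at most $\eta d/2$ variables. If the random maps were not conditioned, all the colours $R_{\tau_1}(v),\dots,R_{\tau_i}(v)$, for $v$ outside the bad cells, would be independent and uniform. By Hoeffding's inequality, (b) would fail with probability at most $2\exp(-\eta^2d/2)$. At most $rq$ random maps are involved, and each is conditioned on an event of probability at least $1/2$. The true probability is thus larger by a factor of at most $2^{rq}=2^{o(d)}$. There are $O(2^{(2r+1)\delta d})$ conditions in (b), and $(2r+1)\delta\le3\eta^2/8$. Hence they all hold with positive probability.
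\end{proof}

\paragraph{Families and the order of constants}
Each proof below follows a fixed finite \emph{plan}, which says how many times Lemma \ref{lem:split} is applied, with which $p$ and $r$, and which products are formed in between. From now on, the constants hidden in $O(\eta)$ and $O(\delta)$ depend only on the plan. After the plan we choose a small $\eta$. Starting from degrees less than $B$, all the degrees we meet are then less than $\Lambda'B$, where $\Lambda'$ depends only on the plan and $\eta$. Next, we choose $B$ with $B^\eta\ge\Lambda'$, and $\delta\le\eta$ so small that the lemma applies with each of the finitely many multiples of $\delta$ that arise. Finally, we let $q$ grow. Consecutive values of $\log N$ have ratio $1+o(1)$, and so bounds in terms of $N$ give statements about all large $t$.

A \emph{family} is a list of $2^{O(\delta)d}$ polynomials $P_\alpha$, tame with a common constant and of degrees less than $\Lambda'B$, together with sets $S_\alpha\subseteq[d]$ called \emph{patterns}. We require that $P_\alpha$ involves only $O(\eta)d$ variables outside $S_\alpha$. The family has \emph{density at most $\rho$} if $|S_\alpha|\le(\rho+O(\eta))d$ for all $\alpha$. In this case, the number of monomials of $\sum_\alpha P_\alpha$ is at most
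\begin{equation}\label{eq:sparse} 2^{O(\delta)d}(\Lambda'B)^{(\rho+O(\eta))d}\le N^{\rho+O(\eta)}\,. \end{equation}
When we apply Lemma \ref{lem:split} to a family, we write $S_\tau:=S_\alpha$ for $\tau\in T_\alpha$. By (a), $F_{\tau,j}$ is the sum of a family with the single pattern $S_\tau\cap R_\tau^{-1}(j)$. A product of a bounded number of sums of families is again the sum of a family, whose patterns are the unions of patterns of the factors.

\section{The roots of $fg+1$}\label{sec:fg}

We begin with the simplest of the three iterations.

\begin{proof}[{\bf Proof of Theorem \ref{thm:fg}}]
For $p=2,3,\dots,p_0$, we will find $a$ and $h$ such that
\begin{itemize}
\item $a^2+h$ oscillates,
\item $a$ is the sum of a family of density at most $1/2$,
\item $h$ is the sum of a family of density at most $p/(2p-2)$.
\end{itemize}
For $p=2$, take $a:=0$ and $h:=\Theta$, with the pattern $[d]$.

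To pass from $p$ to $p+1$, apply Lemma \ref{lem:split} to the family of $h$, with $p$ colours and $r=2$. Let $\WW$ consist of $[d]$ and of the patterns of $a$ and $h$. Put $f_\tau:=F_{\tau,1}$ and $g_\tau:=F_{\tau,2}\cdots F_{\tau,p}$, so that $h=\sum_\tau f_\tau g_\tau$. Their patterns are $S_\tau\cap R_\tau^{-1}(1)$ and $S_\tau\setminus R_\tau^{-1}(1)$. By (b), both $f:=\sum_\tau f_\tau$ and $g:=\sum_\tau g_\tau$ have density at most $1/2$. For a real $u>0$, let
\[ a':=a+uf+\frac{g}{2u}\,,\qquad h':=-\sum_{\tau\ne\tau'}f_\tau g_{\tau'}-2u\,af-u^2f^2\,. \]
Then
\[ a'^2+h'=a^2+h+\frac{ag}{u}+\frac{g^2}{4u^2}\,, \]
which oscillates if $u$ is large. The density of $a'$ is at most $1/2$.

Consider $h'$. The terms $f_\tau^2$ have density at most $1/2$. Every other term is a multiple of the product of some $f_\tau$ with a member of the family of $a$, or with $f_{\tau'}$ or $g_{\tau'}$ where $\tau'\ne\tau$. Let $W$ be the pattern of this second factor, so that $|W|\le(1/2+O(\eta))d$. By (b),
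\[ |W\cup R_\tau^{-1}(1)|\le\frac dp+\Big(1-\frac1p\Big)|W|+O(\eta)d\le\Big(\frac{p+1}{2p}+O(\eta)\Big)d\,. \]
This completes the inductive step.

Take $p_0$ large and then $\eta$ small. By (\ref{eq:sparse}), the final $a$ and $h$ are $N^{1/2+\epsilon'}$-sparse, with $\epsilon'$ as small as we wish. It remains to observe that
\[ (1+ua)(-1+ua+u^2h)+1=u^2\,(a^2+h+u\,ah) \]
oscillates for a small $u>0$, and to make the substitution (\ref{eq:subst}).
\end{proof}

\section{Sums of products and systems of equations}

The argument above stops at density $1/2$. Below it, two patterns can be disjoint, and mixing them need not lose any variables. We now show that losses nevertheless occur within a bounded number of steps, provided that the terms are sorted according to the order of their labels.

\subsection{The decay of cross terms}

Fix $\epsilon\in(0,1/2]$. A \emph{type} over $[p]$ is a sequence $(J_1,\dots,J_n)$ of non-empty subsets of $[p]$ such that $\sum_i|J_i|\le p$ and $|J_i|\le(1-\epsilon)p$ for every $i$.

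Consider the following random process, which resembles a system of coalescing particles. We have disjoint linearly ordered finite sets $X_0,X_1,\dots$, called \emph{levels}. Every $x\in X_s$ receives an independent uniformly random colour $R_x\in[p_s]$. For every $s$, one type $(J_1,\dots,J_n)$ over $[p_s]$ is given, and every $x\in X_{s+1}$ has \emph{parents} $x_1<\dots<x_n$ in $X_s$. Let $U_x$ be the certain event if $x\in X_0$, and otherwise
\[ U_x:=\bigcup_{i=1}^n\big(U_{x_i}\cap\{R_{x_i}\in J_i\}\big)\,. \]
Thus $U_x$ depends only on the colours at levels preceding that of $x$.

\begin{lemma}\label{lem:decay}
There is an $s_0$, depending only on $\epsilon$, such that $\Pr[U_x]\le\epsilon$ for every $x\in X_{s_0}$.
\end{lemma}

\begin{proof}
Let $\theta:=\epsilon^2/16$ and $L:=\lceil4/\epsilon\rceil$, and let $\gamma>0$ be sufficiently small in terms of $\epsilon$. Suppose that all the events at level $s$ have probability at most $\rho$, where $\rho\ge\epsilon$. It is enough to show that those at level $s+L$ have probability at most $\rho-\gamma\theta^L$.

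For $x$ at a level after $s$, let $w_i:=\Pr[R_{x_i}\in J_i]$, and let $Y_x$ be the number of $i$ for which $U_{x_i}$ holds and $R_{x_i}\in J_i$. Then $\E Y_x=\sum_iw_i\Pr[U_{x_i}]$ and $\Pr[U_x]\le\E Y_x-\Pr[Y_x\ge2]$. Since $\sum_iw_i\le1$, the numbers $\Delta(x):=\rho-\Pr[U_x]$ satisfy
\begin{equation}\label{eq:defect} \Delta(x)\ge\sum_iw_i\Delta(x_i)+\Pr[Y_x\ge2]\,. \end{equation}
In particular, they are non-negative from level $s$ on.

We claim that if $\Delta(x)<\gamma$, then $w_i\ge\theta$ for at least two indices $i$. Suppose not. We have $\E Y_x\ge\rho-\gamma$, and a single index contributes at most $(1-\epsilon)\rho$. Hence the random variable $\sum_{i:\,w_i<\theta}w_i\one[U_{x_i}]\in[0,1]$ has expectation at least $\epsilon\rho-\gamma\ge8\theta$. It is therefore at least $4\theta$ with probability at least $4\theta$. When this happens, the indices contributing to it can be divided into two groups, each of weight at least $\theta$. Independently, each group contains an $i$ with $R_{x_i}\in J_i$ with probability at least $1-\exp(-\theta)\ge\theta/2$. This gives $\Pr[Y_x\ge2]\ge\theta^3>\gamma$, contradicting (\ref{eq:defect}).

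Assume now that $x\in X_{s+L}$ has $\Delta(x)<\gamma\theta^L$. We define non-empty sets $A_j\subseteq X_{s+L-j}$, $0\le j\le L$, whose elements have $\Delta<\gamma\theta^{L-j}$. Let $A_0:=\{x\}$. Given $A_j$ with $j<L$, the claim provides two indices $i<i'$ of weight at least $\theta$ in the relevant type. Call the corresponding parents \emph{left} and \emph{right}, and let $A_{j+1}$ be the set of the left and right parents of elements of $A_j$. The bound on $\Delta$ follows from (\ref{eq:defect}). In particular, $\Pr[U_y]\ge\epsilon/2$ for every $y\in A_j$.

Distinct $y,y'\in A_j$ satisfy
\begin{equation}\label{eq:disjoint} \Pr[U_y\cap U_{y'}]\le\gamma\theta^{-2L}\,. \end{equation}
To see this, follow two chains of left and right parents backwards from $y$ and $y'$ to $x$, and let $x'$ be their first common element. The at most $2L$ elements preceding $x'$ on the chains are distinct, and their colours are independent of $U_y\cap U_{y'}$. If $U_y\cap U_{y'}$ holds and each of these colours lies in the appropriate set $J_i$, then $Y_{x'}\ge2$. Hence $\theta^{2L}\Pr[U_y\cap U_{y'}]\le\Delta(x')<\gamma$.

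Two elements $y,y'$ of $A_j$ cannot have the same left parent, for then $\Pr[U_y\cap U_{y'}]\ge\theta\epsilon/2$, contrary to (\ref{eq:disjoint}). Moreover, the element of $A_j$ with the largest left parent has a right parent which is larger still. It follows that $|A_{j+1}|>|A_j|$, and so $A_L$ contains $L+1$ distinct elements. The union of their events has probability at least $(L+1)\epsilon/2-(L+1)^2\gamma\theta^{-2L}>1$, a contradiction.
\end{proof}

Suppose that Lemma \ref{lem:split} has been applied to a family, and order the labels arbitrarily. A \emph{cross term} is a formal product of $p$ factors $F_{\tau,j}$, repetitions allowed, in which every label occurs with at most $(1-\epsilon)p$ different colours. If its labels are $\tau_1<\dots<\tau_n$, and $J_i$ is the set of colours occurring with $\tau_i$, then $(J_1,\dots,J_n)$ is a type. A linear combination of cross terms of one type is the sum of a family, with patterns
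\begin{equation}\label{eq:pattern} \bigcup_{i=1}^n\big(S_{\tau_i}\cap R_{\tau_i}^{-1}(J_i)\big)\,. \end{equation}

Let $P$ be a tame polynomial of degrees less than $B$. A \emph{reduction tree} for $P$ is a tree of depth $s_0$ whose nodes carry families. The root carries $P$ with the pattern $[d]$. An inner node has a number $p$, and one child for every type over $[p]$. We apply Lemma \ref{lem:split} to its family, and write the sum of the family as some \emph{main part} plus a linear combination of cross terms. The terms of each type form the family of the corresponding child. The shape of the tree and the numbers $p$ constitute the plan.

\begin{lemma}\label{lem:tree}
The applications of Lemma \ref{lem:split} in a reduction tree can be made so that $P$ is the sum of the main parts and of an $N^{\epsilon+O(\eta)}$-sparse polynomial. Moreover, the factors $F_{\tau,j}$ at an inner node have $N^{1/p+O(\eta)}$ monomials in total.
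\end{lemma}

\begin{proof}
By (\ref{eq:pattern}), every pattern is a Boolean combination of the colour classes of at most $r$ colourings, where $r$ depends only on the plan. Apply Lemma \ref{lem:split} with this $r$, and let $\WW$ consist of $[d]$ and all intersections of at most $r$ colour classes constructed earlier. By (b) and induction, if $v\in[d]$ is uniformly random, its colours under any $r$ or fewer distinct colourings are within $O(\eta)$ of being independent and uniform.

Fix a branch of the tree. For $s<s_0$, let $X_s$ be the set of labels at its node of depth $s$, and let $X_{s_0}$ index the family at its leaf. An element of $X_{s+1}$ originates from a cross term, whose labels we take as its parents. Comparing (\ref{eq:pattern}) with the definition of $U_x$, we see that the pattern of $x$ has size at most $(\Pr[U_x]+O(\eta))d$. By Lemma \ref{lem:decay}, the leaves have density at most $\epsilon$. Furthermore, a colour class at a node has size at most $(1/p+\eta)d$. Both claims now follow from (\ref{eq:sparse}).
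\end{proof}

\subsection{Proof of Theorem \ref{thm:sum} and Corollary \ref{cor:product}}

\begin{proof}[{\bf Proof of Theorem \ref{thm:sum}}]
Take a reduction tree for $\Theta$, with $1/m$ in the role of $\epsilon$ and $p=m$ at every inner node. Let the main part be $\prod_{j=1}^m\sum_\tau F_{\tau,j}$. It differs from $\sum_\tau\prod_jF_{\tau,j}$ by the products $\prod_jF_{\tau_j,j}$ whose labels are not all equal, and these are cross terms. By Lemma \ref{lem:tree}, $\Theta$ is a sum of $k$ products of $m$ polynomials with $N^{1/m+O(\eta)}$ monomials; the contribution of the leaves counts as one product, padded by ones. The number $k$ exceeds the number of inner nodes by one, and so it depends only on $m$. Take $\eta$ small and substitute (\ref{eq:subst}).
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:product}}]
The last proof applies to every tame $P$ of degrees less than $B$. Use it with a large constant number $p$ of factors, and write each product as a combination of $p$-th powers by polarization. We obtain $P=\sum_{i=1}^{k}c_ia_i^p$, where $k$ depends only on $p$ and the $a_i$ are $N^{2/p}$-sparse. Following Kumar \cite{Kumar}, consider
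\begin{equation}\label{eq:kumar} 1-\prod_{i=1}^k\big(1+c_i(ua_i)^p\big)=-u^pP+u^{2p}(\cdots)\,. \end{equation}
Over the reals, $1+c_i(ua_i)^p$ is a product of at most $p$ polynomials of degree at most two in $ua_i$. Hence the left-hand side has the form $f_1\cdots f_m+1$, where $m=kp$ and the $f_i$ are $N^{5/p}$-sparse. For the claim about roots, take $P=\Theta$ and a small $u>0$.

For Newton polygons, let $3$ divide $q$ and let $B=B_0^9$ for a power of two $B_0$. Take the network from Lemma \ref{lem:theta} for the base $B_0$, and keep only its bits and checking tables. For $0\le c<q$, consider the $c$-th block of $q^3$ digits of $n$ and the numbers $\omega(2c)^2$, $\omega(2c+1)^2$. All three are less than $B_0^{3q^3}=B^{q^3/3}$. Let a table return the monomial, in the variables of the cell $c+1$, whose exponents are their digits in base $B$. The value $P$ of this network is tame. By (\ref{eq:square}), a substitution of Laurent monomials turns it into $\sum_{n<N^{1/9}}x^ny^{n^2}$. Every point $(n,n^2)$ is the unique minimizer of $(i,j)\mapsto j-2ni$ on the support of this polynomial. Put $u:=y^M$ in (\ref{eq:kumar}). For large $M$, the $f_i$ are polynomials, and all the $N^{1/9}$ points $(n,n^2+pM)$ are vertices of the Newton polygon. It is enough to take $p>45C$.
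\end{proof}

\subsection{Proof of Theorem \ref{thm:plane}}\label{sec:plane}

We now need a main part in which only one sparse polynomial is raised to a high power. This is provided by a formal identity.

\begin{lemma}\label{lem:power}
Let $e\ge1$ and $p\ge5e$. Let $F_{\tau,j}$, $\tau\in T$, $j\in[p]$, be indeterminates and $Y:=\sum_{\tau,j}F_{\tau,j}$. Then
\[ \sum_\tau\prod_{j=1}^pF_{\tau,j}=\sum_{i=0}^{4e+1}A_iY^{p-i}+H\,, \]
where $A_i$ is homogeneous of degree $i$, and $H$ is a linear combination of monomials of degree $p$ in which every $\tau$ occurs with fewer than $p-e$ different $j$.
\end{lemma}

\begin{proof}
We first construct a polynomial $\psi(n_1,\dots,n_p)$ of degree at most $4e+1$ such that $\psi(1,\dots,1)=1$, and $\psi(n)=0$ for every other $n\in\N^p$ with $\sum_jn_j\le p$ which either has $\sum_jn_j\le e$ or has at least $p-e$ non-zero coordinates. (Here $\N$ contains zero.)

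Let $\psi_1$ be the polynomial in $\sum_jn_j$ of degree $2e+1$ which vanishes at $0,\dots,e$ and at $p-e,\dots,p-1$, and equals one at $p$. On $\N$, we can write $\one[n_j\le1]=\sum_{k\ge0}c_k\binom{n_j}{k}$ with $c_0=1$ and $c_1=0$. Hence
\[ \one[n_1,\dots,n_p\le1]=\sum_{k_1,\dots,k_p\ne1}\ \prod_jc_{k_j}\binom{n_j}{k_j}\,. \]
Let $\psi_2$ consist of the terms with $\sum_jk_j\le2e$. If $\sum_jn_j=p$ and $n$ has at least $p-e$ non-zero coordinates, then $\sum_{j:\,n_j\ge2}n_j\le2\sum_{j:\,n_j\ge2}(n_j-1)\le2e$. The omitted terms therefore vanish at such an $n$, and we can take $\psi:=\psi_1\psi_2$.

For an exponent vector $n=(n_{\tau,j})$ with sum $p$, let $\varphi(n):=\sum_\tau\psi(n_{\tau,1},\dots,n_{\tau,p})$. If some $\tau$ occurs with at least $p-e$ different $j$, every other label has total exponent at most $e$. In this case, $\varphi(n)=1$ if the monomial is $\prod_jF_{\tau,j}$, and $\varphi(n)=0$ otherwise. Thus if we multiply every term of $Y^p/p!$ by $\varphi$ of its exponent vector, we obtain $\sum_\tau\prod_jF_{\tau,j}-H$ with $H$ as required. This operation is a polynomial of degree at most $4e+1$ in the operators $F_{\tau,j}\,\partial/\partial F_{\tau,j}$. Its result therefore has the form $\sum_{i\le4e+1}A_iY^{p-i}$.
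\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:plane}}]
Let $1/\epsilon$ be an integer larger than $5$ and than $7C$. We use a reduction tree for $\Theta$. Number its inner nodes $l=1,2,\dots$ level by level, and give the node $l$ the number $p_l:=\epsilon^{-l}$. The depth $s_0$ does not depend on these numbers, and every node has finitely many children. Hence this defines a finite plan, which depends only on $\epsilon$.

At the node $l$, take the main part from Lemma \ref{lem:power} with $p=p_l$ and $e=\epsilon p_l$. The monomials of $H$ are cross terms, and Lemma \ref{lem:tree} gives
\[ \Theta=h+\sum_l\ \sum_{i\le5\epsilon p_l}A_{l,i}\,Y_l^{p_l-i}\,. \]
Here $h$ is $N^{\epsilon+O(\eta)}$-sparse and $Y_l$ is $N^{1/p_l+O(\eta)}$-sparse. Since $A_{l,i}$ has degree $i$ in the factors at the node $l$, it is $N^{5\epsilon+O(\eta)}$-sparse.

It remains to store all the $Y_l$ in a single unknown $y$. For a real $u>0$, let
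\[ a:=\sum_lu^lY_l\,,\qquad G:=h+\sum_l\sum_iA_{l,i}\Big(u^{-l}\big(y-\sum_{l'>l}u^{l'}Y_{l'}\big)\Big)^{p_l-i}\,. \]
For $y=a$, the expression raised to the power $p_l-i$ equals $Y_l+\sum_{l'<l}u^{l'-l}Y_{l'}$. Hence $G(z,a)$ tends to $\Theta$ as $u\to\infty$, and it oscillates for large $u$.

The polynomial $a$ is $N^{\epsilon+O(\eta)}$-sparse. The polynomial $y-\sum_{l'>l}u^{l'}Y_{l'}$ is $N^{\epsilon/p_l+O(\eta)}$-sparse, because $p_{l'}\ge p_l/\epsilon$ for $l'>l$. Its powers up to $p_l$ are therefore $N^{\epsilon+O(\eta)}$-sparse, and $G$ is $N^{6\epsilon+O(\eta)}$-sparse. The degree of $G$ in $y$ is at most $D:=\max_lp_l$, which depends only on $\epsilon$.

Make the substitution (\ref{eq:subst}). Adding a suitable small constant to $G$, we can assume that $G(x,a(x))$ still has at least $N-1$ positive roots and that they are all simple. Replacing $a(x)$ by $a(x)+c$ and $G(x,y)$ by $G(x,y-c)$ for a large $c$, we can also assume that $a$ is positive at these roots. These changes multiply the number of monomials by at most a constant. On the curve $y=a(x)$, the Jacobian determinant of the system is, up to sign, the derivative of $G(x,a(x))$. The system thus has at least $N-1$ non-degenerate positive solutions. If $\eta$ is small, both equations have at most $N^{7\epsilon}$ monomials, and $7\epsilon C<1$.
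\end{proof}

\begin{thebibliography}{99}

\bibitem{Bihan} F. Bihan. Polynomial systems with $\binom{n+k}{n}$ positive solutions. arXiv:2612.02674, 2026.

\bibitem{BS} F. Bihan and F. Sottile. New fewnomial upper bounds from Gale dual polynomial systems. \emph{Moscow Math. J.}, 7:387--407, 2007.

\bibitem{BET} P. B\"urgisser, A. Erg\"ur, and J. Tonelli-Cueto. On the number of real zeros of random fewnomials. \emph{SIAM J. Appl. Algebra Geom.}, 3:721--732, 2019.

\bibitem{SAT} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, Hexagon 2610.00577, 2026. Cited after \cite{Frijio}.

\bibitem{Frijio} D. Frijio. A disproof of the $\tau$-conjecture for Newton polygons. arXiv:2612.49731, 2026.

\bibitem{Gerko} A. Gerko (contributor). Superpolynomially many limit cycles in planar polynomial systems. Preprint, Hexagon 2612.06171, 2026. Cited after \cite{Frijio}.

\bibitem{Haas} B. Haas. A simple counterexample to Kouchnirenko's conjecture. \emph{Beitr\"age Algebra Geom.}, 43:1--8, 2002.

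\bibitem{Hrubes} P. Hrube\v{s}. On the distribution of runners on a circle. \emph{European J. Combin.}, 89:103137, 2020.

\bibitem{JPSZ} G. Jindal, A. Pandey, H. Shukla, and C. Zisopoulos. How many zeros of a random sparse polynomial are real? arXiv:1911.02540, 2019.

\bibitem{Kho} A. G. Khovanskii. \emph{Fewnomials}. American Mathematical Society, 1991.

\bibitem{Koiran} P. Koiran. Shallow circuits with high-powered inputs. In \emph{Innovations in Computer Science}, pages 309--320, 2011.

\bibitem{KPT} P. Koiran, N. Portier, and S. Tavenas. On the intersection of a sparse curve and a low-degree curve: a polynomial version of the lost theorem. \emph{Discrete Comput. Geom.}, 53:48--63, 2015.

\bibitem{KPTT} P. Koiran, N. Portier, S. Tavenas, and S. Thomass\'e. A $\tau$-conjecture for Newton polygons. \emph{Found. Comput. Math.}, 15:185--197, 2015.

\bibitem{Kumar} M. Kumar. On the power of border of depth-3 arithmetic circuits. \emph{ACM Trans. Comput. Theory}, 12(1), 2020.

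\bibitem{OpenAI} OpenAI. Arithmetic tensor geometry. Preprint, 2026. Cited after \cite{Frijio}.

\end{thebibliography}
\end{document}
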